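# On the cohomology of Bernoulli shifts of 3-manifold groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every circle-valued 1-cocycle for a Bernoulli shift of a lattice in $PSL_2(\mathbb C)$ is cohomologous to a character. It follows that, for an infinite fundamental group $G$ of a compact 3-manifold, the first cohomology group of a Bernoulli shift equals the character group of $G$ exactly when $G$ is nonamenable and its first $\ell^2$-Betti number vanishes.

## 1. Introduction

Throughout, $G$ is a countably infinite group and $X_0$ is a standard probability space which is not a single atom. The *Bernoulli shift* with base $X_0$ is the action $\sigma$ of $G$ on $X=X_0^G$ by translation of coordinates. It is mixing, and it induces an action on the group $\mathcal U(X)$ of measurable functions $X\to\mathbb T$.

The *1-cocycles* of $\sigma$ are the maps $w:G\to\mathcal U(X)$ with $w_{gh}=w_g\sigma_g(w_h)$. Dividing by the *coboundaries* $g\mapsto u\sigma_g(u^*)$ gives the *first cohomology group* $H^1(\sigma)$. By mixing, distinct characters of $G$ give distinct classes. We write $H^1(\sigma)=\mathrm{Char}(G)$ when there are no other classes.

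Popa and Sasyk [PS] proved this equality when $G$ has an infinite normal subgroup with the relative property (T). Popa extended it to noncommutative targets, and to groups with an infinite normal subgroup whose centralizer is nonamenable ([Po1], [Po2]). Later results cover groups with $L^2$-rigid von Neumann algebra [PeS], nonamenable inner amenable groups [TD], and groups measure equivalent to the basic examples [BT]. On the other hand, the equality fails if $G$ is amenable or $\beta_1^{(2)}(G)>0$ ([S], [PeS]). Popa conjectured that these are the only obstructions to cocycle superrigidity of Bernoulli shifts (see [I, Problem IV]).

Lattices in $PSL_2(\mathbb C)$ are a natural test case. Their first $\ell^2$-Betti number vanishes. However, they have the Haagerup property, they are not inner amenable, and their infinite subgroups have amenable centralizers. We know of no earlier computation of $H^1(\sigma)$ for any of them. In this paper we settle this case, and with it the circle-valued conjecture for all compact 3-manifold groups.

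**Theorem.** *Suppose that $G$ has a finite index subgroup isomorphic to the fundamental group of a compact 3-manifold, and let $\sigma$ be any Bernoulli shift of $G$. Then $H^1(\sigma)=\mathrm{Char}(G)$ if and only if $G$ is nonamenable and $\beta_1^{(2)}(G)=0$.*

**Corollary.** *If $G$ has a normal subgroup isomorphic to a lattice in $PSL_2(\mathbb C)$, then $H^1(\sigma)=\mathrm{Char}(G)$ for every Bernoulli shift $\sigma$ of $G$. If $G$ is the group of a nontrivial knot, then $H^1(\sigma)=\mathbb T$.*

The proof keeps the malleability and weak mixing arguments of [PS], and replaces property (T) by a martingale estimate. A cocycle close to 1 defines a small real 2-chain $\theta$ in hyperbolic space, whose boundary is an integral 1-cycle. If this cycle can be removed, the cocycle has a real logarithm, and the vanishing of $\beta_1^{(2)}$ applies. We realize the base as Wiener space and reveal it gradually in time. Roughly, revealing a non-removable cycle of density $\delta$ uses up at least $c/\log(1/\delta)$ of the variance of $\theta$. These amounts are not summable along a geometric sequence of densities, so no such cycle exists.

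Several tools are borrowed. Lemma 2.7 is a weighted variant of Frączyk's theorem that sparse factors of i.i.d. are approximately hyperfinite [Fr]. We prove it with Föllmer's drift [Fo] and the coupling in [AS]. The random dyadic grids come from [NTV], and Lemma 3.2 is modelled on the Carleson embedding theorem. Brownian labels were used to study factors of i.i.d. in [NSZ].

## 2. Preliminaries

We fix $p=4/3$.

**2.1. Definition.** As in [PS], a map $w:G\to\mathcal U(X)$ is a *weak 1-cocycle* if the cocycle identity holds modulo scalars. It is a *weak coboundary* if there is $u\in\mathcal U(X)$ with $w_g\in\mathbb T\,u\sigma_g(u^*)$ for all $g$. We call $G$ *$\mathbb T$-rigid* if every weak 1-cocycle for every Bernoulli shift of $G$ is a weak coboundary.

For a genuine cocycle these scalars form a character. Hence $\mathbb T$-rigidity implies $H^1(\sigma)=\mathrm{Char}(G)$.

**2.2. Lemma.** *A weak 1-cocycle $w$ for a Bernoulli shift is a weak coboundary in each of the following cases.*

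*1°. It becomes a weak coboundary when pulled back along a measure preserving map of bases $Y_0\to X_0$.*

*2°. The cocycle $w\otimes w^*$ on $X\times X$ is a weak coboundary.*

*Proof.* 1°. Let $u\in\mathcal U(Y_0^G)$ untwist $w$. The relatively independent self-joining of $Y_0^G$ over $X$ is a Bernoulli shift. On it, $u\otimes u^*$ is invariant, hence constant. The constant equals $|\mathbb E(u|X)|^2\ge0$, so it is 1. Thus $u$ is a function on $X$.

2°. Regard the untwisting function as the kernel of a Hilbert–Schmidt operator $T\neq0$ on $L^2(X)$. Conjugation by the unitary $w_g\sigma_g$ multiplies $T$ by a scalar, so it fixes $TT^*$. These unitaries therefore have a common nonzero finite dimensional invariant subspace. By [PS, Lemmas 2.4 and 2.5], this implies that $w$ is a weak coboundary. $\square$

**2.3. Lemma.** *Let $G$ be finitely generated and nonamenable, with $\beta_1^{(2)}(G)=0$. Every additive cocycle $b:G\to L^p(X,\mathbb R)$ is the sum of a homomorphism $G\to\mathbb R$ and a coboundary.*

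*Proof.* Subtracting the homomorphism $\mathbb Eb_g$, we may assume that $b$ takes values in the mean zero subspace $L^p_0$. Let $F\ni e$ be a finite symmetric generating set and put $M=|F|^{-1}\sum_{g\in F}\sigma_g$. By nonamenability, $\|M\|<1$ on $L^2_0$. Interpolation with $L^1$ shows that $\|M^k\|$ decays exponentially on $L_0^p$, so $1-M$ is invertible there. After subtracting a coboundary we may thus assume $\sum_{g\in F}b_g=0$.

Let $\psi$ be a bounded mean zero function of finitely many coordinates. Its translates split into finitely many independent families, so $\|\sum a_g\sigma_g\psi\|_4\le C_\psi\|a\|_2$. Hence $f\mapsto(\mathbb E[f\sigma_g\psi])_g$ is a bounded equivariant map $L^p\to\ell^2G$.

Since $H^1(G,\ell^2G)=0$ by [PT, Corollary 2.4], the image of $b$ is the coboundary of some $\xi\in\ell^2G$. The normalization of $b$ gives $M\xi=\xi$, so $\xi=0$. These maps separate the points of $L^p_0$, and therefore $b=0$. $\square$

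**2.4. Random chains.** Until the end of Section 3, $\Gamma$ is a torsion-free lattice in $PSL_2(\mathbb C)$. The letters $C,c$ denote positive constants that depend only on $\Gamma$, with subscripts indicating further dependence.

Let $\mathbb H=\mathbb C\times(0,\infty)$ be hyperbolic 3-space. We scale the metric so that the map $\Lambda(\zeta,s)=(\zeta,2s)$ moves every point by distance 1. Balls of radius $r\ge1$ then have volume comparable to $4^r$. We fix a Borel fundamental domain $\mathcal D$ for $\Gamma$ and normalize its volume to be 1.

We work on a Bernoulli space $\Omega=\Omega_0^\Gamma$, whose coordinates we call *labels*. *Adding labels* means multiplying $\Omega_0$ by another standard probability space. A *random* object always means a measurable, $\Gamma$-equivariant function of the labels.

Use the labels to produce a sequence of independent Poisson processes of intensity 1 on $\mathbb H$. At step $j$, keep those points of the $j$-th process which are at distance $>1$ from its other points and from all points kept earlier. The resulting set is 1-separated and almost surely 2-dense. Let $V$ be its Voronoi complex.

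The cells of $V$ are convex polyhedra of diameter at most 4, and boundedly many of them meet any unit ball. Independent uniform marks on the Voronoi centers order the cells. We use this order to orient the vertices, edges and faces, and to make all finite choices equivariantly. The 3-cells are oriented as $\mathbb H$. Each cell $\tau$ is represented by its circumcenter $x_\tau$, which is used to measure distances.

A *chain* is an arbitrary real function on the cells of a given dimension. For vertices $u,v$, let $[u,v]=-[v,u]$ be a shortest edge path from $u$ to $v$.

An integral 1-cycle supported in a ball of radius $D$, with coefficients at most $D$, bounds an integral 2-chain whose coefficients and diameter of support are at most $C_D$. Indeed, the cycle is null-homologous in the subcomplex generated by the cells meeting the ball, and this subcomplex has one of finitely many combinatorial types. We always *fill* cycles with these bounds, and we fill $0$ by $0$.

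For a random function $f$ on cells, respectively on points, put
$$\mathbf Mf=\mathbb E\sum_{x_\tau\in\mathcal D}f(\tau),\qquad\text{respectively}\qquad \mathbf Mf=\mathbb E\int_{\mathcal D}f(x)\,dx .$$
Put $\|f\|_q=(\mathbf M|f|^q)^{1/q}$, and $|A|=\mathbf M1_A$ for a random set $A$ of cells. Then $|A|\le C$.

We use freely the mass transport principle: for a random kernel $k\ge0$, the functions $\sum_\tau k(\cdot,\tau)$ and $\sum_\tau k(\tau,\cdot)$ have the same $\mathbf M$. The same holds when one or both variables range over points. In particular, random operators with bounded range and bounded coefficients are bounded for each $\|\cdot\|_q$.

**2.5. Pushing chains towards infinity.** A *grid* is the nested family of squares
$$2^j\big([0,1)^2+k\big)+\sum_{i<j}2^i\epsilon_i\subset\mathbb C,\qquad j\in\mathbb Z,\ k\in\mathbb Z^2 ,$$
where $\epsilon_i\in\{0,1\}^2$. We take the $\epsilon_i$ independent and uniform, so each generation of squares is uniformly translated.

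For a square $Q$, let $v_Q$ be a vertex nearest to the point (center of $Q$, side of $Q$). If $Q\subset Q'$, let $[Q,Q']=-[Q',Q]$ be the sum of the paths $[v_{Q_i},v_{Q_{i+1}}]$ along the successive ancestors $Q=Q_0,\dots,Q_k=Q'$. If $Q,Q'$ are disjoint, let $[Q,Q']=[v_Q,v_{Q'}]$.

For a vertex $u=(\zeta,s)$ and $r\ge1$, let $Q_r(u)$ be the square containing $\zeta$ whose side lies in $[2^rs,2^{r+1}s)$. For an edge $e$ from $u$ to $v$, put $\Pi_re=[Q_r(u),Q_r(v)]$, and let $\Pi_0e=e$. For a face $f$, let $\mathsf P_rf$ fill the cycle $\Pi_r\partial f$. Let $\mathsf H_re$ fill the cycle
$$\Pi_re+[Q_r(v),Q_{r+1}(v)]-\Pi_{r+1}e-[Q_r(u),Q_{r+1}(u)].$$
For $r=0$, the brackets here are replaced by $[v,v_{Q_1(v)}]$ and $[u,v_{Q_1(u)}]$.

The images of a cell $\tau$ under these operators have bounded coefficients. They and their boundaries lie within a fixed distance $C_1$ of $\Lambda^r\tau$. By telescoping, every 2-chain $\vartheta$ satisfies
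$$\partial\vartheta=\partial\Big(\sum_{j=0}^{r-1}\mathsf H_j\partial\vartheta+\mathsf P_r\vartheta\Big),\qquad r\ge1. \tag{2.5.1}$$

Call $\tau$ *$r$-split* if it has vertices $u,v$ with $Q_r(u)\cap Q_r(v)=\emptyset$. If $\tau$ is not $r$-split, the squares involved are totally ordered by inclusion. The cycles filled above are then zero, so $\mathsf H_r$ and $\mathsf P_r$ vanish on $\tau$.

A split cell at height $s$ lies horizontally within $Cs$ of the boundary of a square of side comparable to $2^rs$. This has two consequences.

(a) A given cell is $r$-split with probability at most $C2^{-r}$.

(b) For every grid and every $x\in\mathbb H$, at most $C2^r$ cells $\tau$ are $r$-split and satisfy $d(x,\Lambda^r\tau)\le C_1$. Indeed, these cells lie along boundedly many grid segments, at a height comparable to $2^{-r}$ times their length.

For $g\in\Gamma$, carry out this construction in the coordinates transported by $g$, and put $\Lambda_g=g\Lambda g^{-1}$. Averaging over the grid, with $V$ fixed, gives operators $\mathsf H_{r,g}$ and $\mathsf P_{r,g}$ which still satisfy (2.5.1). By (a), the values at a cell $\kappa$ of $\mathsf H_{r,g}\xi$, of $\mathsf P_{r,g}\xi$ and of their boundaries are bounded by
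$$C\,2^{-r}\sum_{d(\kappa,\Lambda_g^r\tau)\le C_1}|\xi(\tau)|. \tag{2.5.2}$$

**2.6. Lemma.** *Put $T_rf(\kappa)=4^{-r}\sum_{d(\kappa,\tau)\le r+2C_1}f(\tau)$. For random $f\ge0$ and $q\in\{p,2\}$,*
$$\|(T_rf-C\,\mathbf Mf)_+\|_q\le Ce^{-cr}\|f\|_q .$$

*Proof.* The square integrable random functions on $\mathbb H$ form the sum of $L^2(\Gamma\backslash\mathbb H)$ and a multiple of $L^2(\mathbb H)$, because $L^2_0(\Omega)$ is a multiple of $\ell^2\Gamma$. So the Laplacian has a spectral gap off the constants.

In curvature $-1$, averaging over spheres of radius $t$ acts at the spectral value $1-s^2$ as $\sinh(st)/(s\sinh t)$. Hence the average $\mathcal A_r$ over balls of radius $r$ satisfies $\|\mathcal A_r-\mathbf M\|\le Ce^{-cr}$ on $L^2$. By interpolation with $L^1$, the same holds on $L^p$.

Now put $\tilde f(x)=\sum_{d(x,\tau)\le1}f(\tau)$. Then $T_rf(\kappa)\le C\mathcal A_{r+2C_1+2}\tilde f(x)$ whenever $d(x,\kappa)\le1$. Mass transport finishes the proof. $\square$

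**2.7. Lemma.** *Given $D,\eta>0$, there is $a>0$ with the following property. Let $W\ge0$ be a random function on cells with $\mathbf MW<\infty$ and $|\{W>0\}|\le a$. After adding labels, there is a random map $\mathbf g$ from vertices to $\Gamma$ such that*
$$\mathbf M(W1_{\rm bad})\le\eta\,\mathbf MW .$$
*Here a cell is* bad *if $\mathbf g$ is not constant on the vertices within distance $D$ of it.*

*Proof.* Assume $\mathbf MW>0$ and put $\widetilde W(x)=\sum_\tau8^{-d(x,\tau)}W(\tau)$. This function is almost surely positive, and
$$\mathbf M\widetilde W=C\,\mathbf MW,\qquad \widetilde W(x)\le8^{d(x,x')}\widetilde W(x').$$
Let $\mathbb Q$ be the probability measure on $\mathcal D\times\Omega$ with density proportional to $\widetilde W$, and let $D'=2D+2$. It suffices to find random probability measures $\nu_x$ on $\Gamma$, for $x\in\mathbb H$, such that
$$\int\Big(\int_{B(x,D')}\|\nu_x-\nu_{x'}\|_1\,dx'\Big)\,d\mathbb Q \tag{2.7.1}$$
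is as small as we wish when $a$ is small.

Indeed, let $\bar\nu_u$ be the average of $\nu_x$ over $B(u,1)$. Add independent exponential labels $\mathcal E_g$, and let $\mathbf g(u)$ minimize $\mathcal E_g/\bar\nu_u(g)$. Given the old labels, the probability that $\mathbf g(u)=\mathbf g(v)=g$ is at least
$$\min(\bar\nu_u(g),\bar\nu_v(g))\Big/\sum_h\max(\bar\nu_u(h),\bar\nu_v(h)).$$
So $\mathbf g(u)\ne\mathbf g(v)$ has probability at most $\|\bar\nu_u-\bar\nu_v\|_1$. By mass transport, $\mathbf M(W1_{\rm bad})/\mathbf MW$ is at most $C_D$ times (2.7.1).

For this proof only, identify the whole label at $g$ with a Brownian path $(B^g_t)_{t\in[0,1]}$. Let $Z^x_t$ be the martingale with terminal value $\widetilde W(x)/\mathbb E\widetilde W(x)$, and write
$$dZ_t^x=Z_t^x\sum_gv^x_t(g)\,dB^g_t .$$
Norms of $v^x$ are taken in $L^2([0,1]\times\Gamma)$. We have $|\log(Z_t^x/Z_t^{x'})|\le5d(x,x')$. Under the measure $Z_1^x\,d\mathbb P$, Girsanov's theorem shows that this logarithm is a local martingale plus $\frac12\int_0^t|v_s^x-v_s^{x'}|^2ds$. Therefore
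$$\mathbb E\big[Z^x_1\|v^x-v^{x'}\|^2\big]\le10\,d(x,x').\tag{2.7.2}$$
In particular $v^x$ has a jointly measurable version.

Put $\nu_x(g)=\int_0^1|v_t^x(g)|^2dt/\|v^x\|^2$. If $v^x=0$, use instead the point mass at the element $g$ with $x\in g\mathcal D$. Then
$$\|\nu_x-\nu_{x'}\|_1\le4\|v^x-v^{x'}\|/\|v^x\|.\tag{2.7.3}$$

Let $U_x$ be the event that $x$ is within distance $\ell$ of $\{W>0\}$. Its complement has $\mathbb Q$-measure at most $C2^{-\ell}$. If $x$ lies in a set $K$ that is compact modulo $\Gamma$, then $\mathbb P(U_x)\le C_{K,\ell}\,a$. Moreover $\mathbb E[(Z^x_1)^2e^{-\|v^x\|^2}]\le1$, since this is the expectation of an exponential local martingale. By Cauchy–Schwarz,
$$\mathbb Q(x\in K,\ \|v^x\|^2\le T)\le C2^{-\ell}+(e^TC_{K,\ell}\,a)^{1/2}.$$
Choose $T$ large, then $\ell$ large, then $a$ small. By (2.7.2) and (2.7.3), the contribution of $x\in K$ to (2.7.1) is as small as we wish. This proves the lemma if $\Gamma$ is cocompact.

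Otherwise, take an invariant family of disjoint horoballs with cocompact complement, and let $h(x)$ be the distance from $x$ to this complement. Fix a large $J$ and take $K=\{h\le3JD'\}$. One of the disjoint layers $\{|h-3jD'|\le D'\}$, $1\le j\le J$, has $\mathbb Q$-measure at most $1/J$. Keep the above $\nu_x$ where $h(x)\le3jD'$.

In the remaining region we redefine $\nu_x$. For one horoball in each orbit, choose a fundamental domain $\mathcal D'$ for its stabilizer $\mathbb Z^2$, and a finite subset $F$ of this stabilizer. For $x\in g\mathcal D'$, let $\nu_x$ be uniform on $gF$. As $F$ runs through a Følner sequence, the contribution of the points beyond the chosen layer tends to 0 by dominated convergence. The layer itself contributes at most $C_D/J$. $\square$

## 3. The main result

**3.1. Theorem.** *Every torsion-free lattice $\Gamma\subset PSL_2(\mathbb C)$ is $\mathbb T$-rigid.*

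*Proof.* The main step is to show that the boundary of a small random 2-chain can be removed if it is integral. We do this in Lemmas 3.2–3.6, using standard stochastic calculus [RY].

From now on the label at $g$ includes a Brownian motion $(B_t^g)_{t\in[0,1]}$. All other labels, including those defining $V$ and all those added later, generate a $\sigma$-algebra $\mathcal F_0$. Let $\mathcal F_t$ be generated by $\mathcal F_0$ and the Brownian motions up to time $t$, and let $E_t$ be the conditional expectation on $\mathcal F_t$.

Martingale representation, applied to each coefficient of a random chain $y$ with $\|y\|_p<\infty$, gives
$$E_ty=E_0y+\sum_g\int_0^t\nabla^g_sy\,dB_s^g .$$
The operation $\nabla$ is equivariant and commutes with $\partial$. Put
$$Sy=\Big(\int_0^1\sum_g|\nabla_t^gy|^2dt\Big)^{1/2}.$$
By the Burkholder–Davis–Gundy and Doob inequalities, $\|Sy\|_p$ is comparable to $\|y-E_0y\|_p$.

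We measure chains by $[y]=\mathbf M(|y|+|y|^p)$. Note that $[y\pm y']\le2[y]+2[y']$ and $[E_ty]\le[y]$. An integral chain $z$ satisfies $|\operatorname{supp}z|\le\|z\|_p^p\le[z]\le2\|z\|_p^p$.

For an interval $I=[r_1,r_2]$ of nonnegative integers, of cardinality $\#I$, put
$$S_Iy(\kappa)^2=\int_0^1\sum_g\Big(\sum_{r\in I}2^{-r}\sum_{d(\kappa,\Lambda_g^r\tau)\le C_1}|\nabla_t^gy(\tau)|\Big)^2dt .$$

**3.2. Lemma.** *Suppose $[y]\le\delta\le1$.*

*1°. For every $r\ge0$, we have $\|S_{\{r\}}y\|_p\le C\delta^{3/4}(\delta^{1/12}+e^{-cr})$.*

*2°. If $A$ is a random set of cells with $|A|\le a\le1/\#I$, then*
$$\|1_AS_Iy\|_p^2\le C\delta\log(e/\delta)\,\big(\#I\,\delta\,a^{1/2}+e^{-cr_1}\big).$$

No adaptedness is required of $A$.

*Proof.* We treat both parts together. Let $\varphi(x)$ be either $x^{2/3}$ or $\min(x,x^{2/3})$. Both functions are increasing, concave and subadditive. Put
$$Y_t=E_t|y|+\delta,\qquad \mathcal I=\mathbf M\int_0^1\frac{\sum_g|\nabla_t^gy|^2}{\varphi(Y_t)}\,dt,\qquad \omega=\sum_{r\in I}\sup_tT_r\varphi(Y_t).$$

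First we estimate $\mathcal I$. Define $\Psi$ by $\Psi(0)=\Psi'(0)=0$ and $\Psi''(x)=2/\varphi(|x|+\delta)$. Since $Y_t\ge|E_ty|+\delta$, Itô's formula, with localization and Jensen's inequality, gives $\mathcal I\le\mathbf M\Psi(y)$.

For the first choice of $\varphi$, we have $\Psi(x)\le C|x|^p$. For the second, $\Psi(x)\le2|x|\log(1+|x|/\delta)+C|x|^p$. Thus, respectively,
$$\mathcal I\le C\delta,\qquad \mathcal I\le C\delta\log(e/\delta).\tag{3.2.1}$$

Next we estimate $\omega$. We have $\mathbf MY_1\le C\delta$ and $\|Y_1\|_p\le C\delta^{3/4}$. Since $T_r1\le C$, concavity gives
$$T_r\varphi(Y_t)\le C\varphi(T_rY_t)\le C\varphi(\delta)+C\,(T_rY_t-C\,\mathbf MY_1)_+^{2/3}.$$
The process $(T_rY_t-C\,\mathbf MY_1)_+$ is a submartingale. Doob's inequality in $L^p$ and Lemma 2.6 therefore give, for every random set $A$,
$$\|1_A\omega\|_2\le C\big(\#I\,\varphi(\delta)|A|^{1/2}+e^{-cr_1}\delta^{1/2}\big).\tag{3.2.2}$$

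Now let $N_g(\tau,r)$ count the $j\in[r_1,r]$ for which $\Lambda_g^j\tau$ is within distance $C_1$ of $A$. For $\kappa\in A$, Cauchy–Schwarz bounds the square in the definition of $S_Iy(\kappa)$ by
$$\Big(\sum_{r,\tau}4^{-r}\varphi(Y_t(\tau))N_g(\tau,r)^2\Big)\Big(\sum_{r,\tau}\frac{|\nabla_t^gy(\tau)|^2}{\varphi(Y_t(\tau))N_g(\tau,r)^2}\Big).\tag{3.2.3}$$
Both sums run over $r\in I$ and $d(\kappa,\Lambda_g^r\tau)\le C_1$.

In the first factor, $N_g(\tau,r)^2$ is at most twice the number of counted pairs $i\le j$. Each such pair yields cells $\kappa_1,\kappa_2\in A$ with
$$d(\kappa,\kappa_1)\le r-j+2C_1,\qquad d(\kappa_1,\kappa_2)\le j-i+2C_1,\qquad d(\kappa_2,\tau)\le i+C_1 .$$
Write $4^{-r}=4^{-(r-j)}4^{-(j-i)}4^{-i}$ and put $T=\sum_{0\le k<\#I}T_k$. Then the first factor is at most $2(T1_AT1_A\omega)(\kappa)$, for all $g$ and $t$. By Lemma 2.6, the operator $1_AT1_A$ has $L^2$-norm at most $C(1+\#I\,|A|)$.

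Let $F(\kappa)$ be the second factor, summed over $g$ and integrated over $t$. For fixed $g$ and $\tau$, the sum of $N_g(\tau,r)^{-2}$ over the relevant pairs $(r,\kappa)$ with $\kappa\in A$ is at most $C\sum_{k\ge1}k^{-2}$. By mass transport, $\|1_AF\|_1\le C\mathcal I$.

Hölder's inequality, with $\frac32=\frac12+1$, now gives
$$\|1_AS_Iy\|_p^2\le C(1+\#I\,|A|)^2\,\|1_A\omega\|_2\,\mathcal I .$$
Insert (3.2.1) and (3.2.2). For 1°, use the first $\varphi$ and let $A$ consist of all cells. For 2°, use the second $\varphi$. $\square$

**3.3. Lemma.** *There is a constant $C_2$ such that, for all $K\ge1$ and $\eta>0$, the following holds for some $\gamma>0$. Let $\vartheta$ be a random 2-chain and $y=\partial\vartheta$. Suppose that*
$$E_0\vartheta=0,\qquad [y]\le\delta\le\gamma,\qquad \|\vartheta\|_p^2\log(1/\delta)\le\gamma .$$
*Then $y=\partial\mu+\rho$ for random chains $\mu,\rho$ with $\|\mu\|_p^p\le C_2\delta$ and $\|1_A\rho\|_p^p\le\eta\delta$ whenever $|A|\le K\delta$. The random set $A$ may depend on added labels.*

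*Proof.* Let $\epsilon>0$ be small, and put
$$r_0=\lceil\delta^{-1/12}\rceil,\qquad R=\Big\lceil\frac{\epsilon}{\delta\log(1/\delta)}\Big\rceil .$$
We take $\gamma$ small in terms of $\epsilon$ and $K$. In particular $r_0\le R$, $R\delta^{1/2}\ge1$ and $3RK\delta\le1$. Define
$$\mu=\sum_g\int_0^1\Big(\sum_{j<r_0}\mathsf H_{j,g}\nabla_t^gy\Big)dB_t^g,\qquad \rho=y-\partial\mu .$$
By (2.5.2), $S\mu\le C\sum_{j<r_0}S_{\{j\}}y$. So 3.2.1° gives $\|\mu\|_p\le C\delta^{3/4}$, with $C$ independent of $K,\eta,\epsilon$. Consequently $\|\rho\|_p\le C\delta^{3/4}$. Also $E_0\rho=0$.

Apply (2.5.1) to $\nabla_t^g\vartheta$. For every $r\ge r_0$ this gives
$$\nabla_t^g\rho=\partial\Big(\sum_{j=r_0}^{r-1}\mathsf H_{j,g}\nabla_t^gy+\mathsf P_{r,g}\nabla^g_t\vartheta\Big).$$
Averaging over $R\le r<2R$ and using (2.5.2), we get
$$S\rho\le C\,S_{[r_0,2R]}\,y+CR^{-1}S_{[R,2R]}\,\vartheta .$$
Apply 3.2.2° with $a=K\delta$ to $y$. Apply it also to $\vartheta/(C\|\vartheta\|_p)$, with 1 in place of $\delta$. The result is
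$$\begin{aligned}\|1_AS\rho\|_p^2&\le C\delta\log(1/\delta)\big(R\delta(K\delta)^{1/2}+e^{-cr_0}\big)+CR^{-1}(K\delta)^{1/2}\|\vartheta\|_p^2\\&\le CK^{1/2}(\epsilon+\gamma/\epsilon)\,\delta^{3/2}.\end{aligned}\tag{3.3.1}$$

It remains to pass from $S\rho$ to $\rho$. Let $M$ be a continuous martingale starting at 0, with maximal function $M^*$ and square function $S$. Burkholder's good-$\lambda$ inequality [Bu] reads
$$\mathbb P(M^*>2\lambda,\ S\le\alpha\lambda)\le\alpha^2\,\mathbb P(M^*>\lambda).$$
The event $\{2\lambda<|M_1|\le4\lambda,\ S\le\alpha|M_1|\}$ is contained in $\{M^*>2\lambda,\ S\le4\alpha\lambda\}$. Integrating against $\lambda^{p-1}d\lambda$ and using Doob's inequality gives
$$\mathbb E\big[|M_1|^p;\ S\le\alpha|M_1|\big]\le C\alpha^2\,\mathbb E|M_1|^p.$$
Applied to the coefficients of $\rho$, this yields
$$\|1_A\rho\|_p^p\le C\alpha^2\delta+\alpha^{-p}\|1_AS\rho\|_p^p .$$
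By (3.3.1), it suffices to choose $\alpha$, then $\epsilon$, then $\gamma$ small enough. $\square$

The next lemma turns such a real filling into an integral one.

**3.4. Lemma.** *Given $C_3,\epsilon>0$, there are $D,\eta,\gamma,C_4>0$ with the following property. Let $z$ be a random integral 1-cycle with $\|z\|_p^p\le\delta\le\gamma$. Let $A$ be the set of cells within distance $D$ of its support. Suppose that*
$$z=\partial\mu+\rho,\qquad\|\mu\|_p^p\le C_3\delta,\qquad\|1_A\rho\|_p^p\le\eta\delta .$$
*After adding labels, there is a random integral 2-chain $m$ with $\|m\|_p^p\le C_4\delta$ and $\|z-\partial m\|_p^p\le\epsilon\delta$.*

*Proof.* Fix a large integer $L$. Suppose we are given a random map $\mathbf g$ from vertices to $\Gamma$. Add to each $g\in\Gamma$ an independent grid, used in the coordinates transported by $g$.

Let $\pi u=v_{Q_L(u)}$, computed with the grid of $\mathbf g(u)$. For an edge $e$ from $u$ to $v$, put $\Pi e=\Pi_Le$, computed with the same grid, if $\mathbf g(u)=\mathbf g(v)$. Otherwise put $\Pi e=[\pi u,\pi v]$.

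Fill each cycle $e+[v,\pi v]-\Pi e-[u,\pi u]$, and sum these fillings with coefficients $z(e)$. This gives an integral chain $m$ with
$$z-\partial m=\Pi z,\qquad \|m\|_p\le C_L\|z\|_p.$$

The operators $\Pi$ and $\Pi\partial$ have coefficients at most $C_L$ and range at most some $D_L\ge4$, whatever $\mathbf g$ is. Put $D=3D_L$. As $\Pi z$ is supported within $D_L$ of $\operatorname{supp}z$,
$$|\Pi z|\le|\Pi\partial(1_A\mu)|+|\Pi(1_A\rho)|.$$
We have $|A|\le C_D\delta$. For small $\gamma$ we can therefore choose $\mathbf g$ by Lemma 2.7, with $W=1_A|\mu|^p$ and tolerance $\eta$. The bad faces and $\rho$ then contribute at most $C_L(C_3+1)\eta\delta$ to $\|\Pi z\|_p^p$.

Consider the faces which are not bad. Those contributing to a given edge are within $2D_L$ of one another, so they all use the same grid. They must be $L$-split for this grid, so by 2.5(b) there are at most $C2^L$ of them. Each face is $L$-split with conditional probability at most $C2^{-L}$, by 2.5(a), since the grids are independent of $V,\mu,\mathbf g$. By Hölder's inequality and mass transport, these faces contribute at most
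$$C(2^L)^{p-1}\,2^{-L}\|\mu\|_p^p\le C\,2^{-2L/3}C_3\delta .$$
Choose $L$ large, then $\eta$ small, then $\gamma$ small. $\square$

Call a random 2-chain $\theta$ *admissible* if $\|\theta\|_p<\infty$ and $\partial\theta$ is integral. For $s\in[0,1]$ put
$$\Delta_s(\theta)=[(1-E_s)\partial\theta].$$
This is continuous in $s$ and is unchanged by adding labels. It satisfies $\Delta_s(\theta)\le4\Delta_0(\theta)$ and $\Delta_1(\theta)=0$.

**3.5. Lemma.** *There are constants $\eta,\gamma\in(0,1/2)$ and $C_5$ with the following property. Let $\theta$ be admissible, with $0<\delta=\Delta_s(\theta)\le\gamma$. Suppose that a random 2-chain $\vartheta$ satisfies*
$$E_s\vartheta=0,\qquad[(1-E_s)\partial\theta-\partial\vartheta]\le\eta\delta,\qquad\|\vartheta\|_p^2\log(1/\delta)\le\gamma .$$
*After adding labels, there is a random integral 2-chain $m$ with*
$$\|m\|_p^p\le C_5\Delta_s(\theta),\qquad\Delta_s(\theta-m)\le\tfrac12\Delta_s(\theta).\tag{3.5.1}$$

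*Proof.* Put $n=\partial\theta$, $y=\partial\vartheta$ and $h=(1-E_s)n-y$. Then $[y]\le4\delta$.

Add an independent copy of the Brownian motions to $\mathcal F_0$. A prime will indicate that an object is recomputed using the new increments after time $s$. Then $n'$ is $\mathcal F_s$-measurable, and the integral cycle $z=n-n'$ satisfies $\|z\|_p^p\le4\delta$.

Take the constants of Lemma 3.4 for $C_3=4C_2$ and $\epsilon=1/64$. The $D$-neighborhood $A$ of $\operatorname{supp}z$ has $|A|\le C_D\delta$. Lemma 3.3, applied with $4\delta$, gives $y=\partial\mu+\rho$. Hence
$$z=\partial(\mu-\mu')+(\rho-\rho'+h-h').$$
The set $A$ is unchanged when the two families of increments are exchanged. So the restriction of the last term to $A$ has $p$-norm at most $2\|1_A\rho\|_p+2\|h\|_p$. For small $\eta,\gamma$, Lemma 3.4 applies with $4\delta$. It gives $m$ with $\|m\|_p^p\le4C_4\delta$ and $\|z-\partial m\|_p^p\le\delta/16$.

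Finally, $\partial(\theta-m)=n'+(z-\partial m)$. Therefore $\Delta_s(\theta-m)\le4[z-\partial m]\le\delta/2$. $\square$

**3.6. Lemma.** *If $\theta$ is admissible and $\|\theta\|_p$ is small enough, then after adding labels there is a random integral 2-chain $m$ with $\|m\|_p<\infty$ and $\Delta_0(\theta-m)=0$.*

*Proof.* Keep the constants of Lemma 3.5. Call $\theta$ *$s$-reduced* if $\Delta_s(\theta)=0$, or if no integral $m$ satisfies (3.5.1), even after adding labels.

Apply (3.5.1) for as long as possible and sum the resulting geometric series. This shows that for every admissible $\theta$ and every $s$ there is an integral $m$ such that $\theta-m$ is $s$-reduced, with
$$\|m\|_p\le C_6\Delta_s(\theta)^{3/4},\qquad\Delta_s(\theta-m)\le\Delta_s(\theta).\tag{3.6.1}$$
If the process never stops, the limit has $\Delta_s(\theta-m)=0$.

We may thus assume that $\theta$ is 0-reduced, that $\|\theta\|_p\le1$, and that $\delta_*=\Delta_0(\theta)$ is as small as we wish. Suppose that $\delta_*>0$. Put
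$$b=C_6(4\delta_*)^{3/4},\qquad\Delta^*(t)=\inf\{\Delta_t(\theta-m):\ m\text{ integral},\ \|m\|_p\le b\},$$
where $m$ may use added labels. The function $\Delta^*$ is upper semicontinuous, and $\Delta^*(1)=0$.

Moreover $\Delta^*(0)\ge\eta\delta_*$. Otherwise Lemma 3.5 would apply at time 0 with $\vartheta=(1-E_0)m$, because $4b^2\log(1/\delta_*)\le\gamma$. This would contradict that $\theta$ is 0-reduced.

For $k\ge1$ put
$$\delta_k=\eta^k\delta_*,\qquad t_k=\inf\{t:\Delta^*(t)<\delta_k\}.$$
Then $t_1\le t_2\le\cdots$. By semicontinuity and the bound at 0, we have $\Delta^*(t_k)\ge\delta_k$.

Fix $k$ and write $s=t_k$. By (3.6.1), choose $m_1$ with $\|m_1\|_p\le b$ such that $\theta-m_1$ is $s$-reduced and
$$\delta_k\le\Delta_s(\theta-m_1)\le4\delta_* .$$
Next choose $t\ge t_{k+1}$, arbitrarily close to $t_{k+1}$, and $m_2$ with $\|m_2\|_p\le b$ and $\Delta_t(\theta-m_2)<\eta\delta_k$. The chain
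$$\vartheta=(E_t-E_s)\theta-(1-E_s)m_1+(1-E_t)m_2$$
satisfies $E_s\vartheta=0$ and
$$(1-E_s)\partial(\theta-m_1)-\partial\vartheta=(1-E_t)\partial(\theta-m_2).$$
Since $\theta-m_1$ is $s$-reduced, the last hypothesis of Lemma 3.5 must fail. Thus $\|\vartheta\|_p^2\ge\gamma/\log(1/\delta_k)$. Letting $t\to t_{k+1}$, we obtain
$$\|(E_{t_{k+1}}-E_{t_k})\theta\|_p+4b\ge\big(\gamma/\log(1/\delta_k)\big)^{1/2}.$$

For $k\le1/\delta_*$, the right side is at least $c\delta_*^{1/2}$, which exceeds $8b$ when $\delta_*$ is small. Therefore
$$\sum_k\|(E_{t_{k+1}}-E_{t_k})\theta\|_p^2\ \ge\ c\sum_{1\le k\le1/\delta_*}\frac1{k+\log(1/\delta_*)} .$$
The right side tends to infinity as $\delta_*\to0$. On the other hand, since $p\le2$, the reverse Minkowski inequality and Burkholder's inequality bound the left side by
$$\Big\|\Big(\sum_k|(E_{t_{k+1}}-E_{t_k})\theta|^2\Big)^{1/2}\Big\|_p^2\le C\|\theta\|_p^2\le C .$$
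This contradiction proves the lemma. $\square$

We now finish the proof of Theorem 3.1. First let $w$ be a genuine cocycle depending only on the Brownian labels. We claim that $w$ is a weak coboundary if it is close enough to 1, for the topology of pointwise convergence in measure.

For a 3-cell $\tau$ whose Voronoi center lies in $g\mathcal D$, put $U(\tau)=w_g$. Suppose that a face $f$ occurs positively in $\partial\tau$ and negatively in $\partial\kappa$. Define $\theta(f)\in(-\frac12,\frac12]$ by
$$e^{2\pi i\theta(f)}=U(\tau)/U(\kappa).$$
The cocycle identity makes $\theta$ equivariant, and $\partial\partial=0$ makes $\partial\theta$ integral. By dominated convergence, $\|\theta\|_p\to0$ as $w\to1$. So Lemma 3.6 gives an integral $m$, of finite $p$-norm, such that $\partial(\theta-m)$ is $\mathcal F_0$-measurable.

Let a prime now indicate that all the Brownian motions are replaced by an independent copy. Then $\theta-m-\theta'+m'$ is a real 2-cycle. Since $\mathbb H$ is simply connected, this cycle equals $\partial F$ for a real function $F$ on the 3-cells, unique up to a constant. The function $e^{2\pi iF}$ is a constant multiple of $U/U'$.

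Fix $o\in\mathbb H$, and let $\tau_g$ be the almost surely unique 3-cell containing $go$. Then $b_g=F(\tau_g)-F(\tau_e)$ is an additive cocycle. It lies in $L^p(\Omega)$, since it is a sum of boundedly many coefficients of $\partial F$ near the segment from $o$ to $go$. We have $U(\tau_g)=w_g\sigma_g(U(\tau_e))$. With $v=U(\tau_e)/U'(\tau_e)$, it follows that
$$e^{2\pi ib_g}=w_g\,(w_g')^*\,\sigma_g(v)\,v^* .$$
The group $\Gamma$ is finitely generated and nonamenable, and $\beta_1^{(2)}(\Gamma)=0$ by [LL]. By Lemma 2.3, $w(w')^*$ is a weak coboundary. Lemma 2.2 now proves the claim. The claim holds for any nonatomic base, since all such bases are isomorphic.

Finally, let $w$ be any weak 1-cocycle for a Bernoulli shift of $\Gamma$. By 2.2.1° we may assume that the base is Gaussian. Let $\alpha_t$ be the coordinatewise rotation of $X\times X$ by the angle $t$, which commutes with $\Gamma$; this form of the deformation in [PS] appears in [Fu]. The genuine cocycles
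$$w^t=(w\otimes1)\,\alpha_t(w^*\otimes1)$$
tend to 1 as $t\to0$. By the claim, $w^t$ is a weak coboundary for $t=\pi/(2k)$ with $k$ large. Hence so is
$$\prod_{j=0}^{k-1}\alpha_{jt}(w^t)=w\otimes w^* .$$
By 2.2.2°, $w$ is a weak coboundary. This proves Theorem 3.1. $\square$

## 4. Applications

The following extension argument goes back to [PS, Theorem 4.1]. Recall that the restriction of a Bernoulli shift to an infinite subgroup is again a Bernoulli shift.

**4.1. Lemma.** *Let $w$ be a weak 1-cocycle for a Bernoulli shift of $G$, and consider the subgroup $G_w=\{g:w_g\text{ is scalar}\}$.*

*1°. If $G_w\cap gG_wg^{-1}$ is infinite, then $g\in G_w$.*

*2°. If a subgroup $H$ is $\mathbb T$-rigid and $H\cap G_w$ is infinite, then $H\subset G_w$.*

*In particular, a group is $\mathbb T$-rigid if it has a $\mathbb T$-rigid subgroup which is normal or of finite index.*

*Proof.* For $h\in G_w\cap gG_wg^{-1}$, the identity $hg=g(g^{-1}hg)$ gives $\sigma_h(w_g)\in\mathbb Tw_g$. By mixing, $w_g$ is scalar, which proves 1°. In 2°, a function untwisting $w|_H$ is an eigenfunction for $H\cap G_w$, hence scalar. For the last assertion, untwist $w$ on the subgroup and apply 1°. $\square$

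The next statement is essentially due to Schmidt [S] and Peterson–Sinclair [PeS]. We include a proof that covers every base.

**4.2. Lemma.** *If $H^1(\sigma)=\mathrm{Char}(G)$ for some Bernoulli shift $\sigma$, then $G$ is nonamenable and $\beta_1^{(2)}(G)=0$.*

*Proof.* The natural map from $\mathrm{Char}(G)\times\mathcal U(X)/\mathbb T$ to the group of cocycles is a continuous bijective homomorphism of Polish groups. It is therefore a homeomorphism. Consequently
$$\inf_g|\mathbb Ew_g|\to1\quad\text{as the cocycle }w\text{ tends to }1.\tag{4.2.1}$$

If $G$ is amenable, there are asymptotically invariant sets $Y_k$ of measure $1/2$, by [S]. The coboundaries of $2\cdot1_{Y_k}-1$ tend to 1, and by mixing they violate (4.2.1).

Now let $b:G\to\ell^2(G,\mathbb R)$ be a cocycle. Choose a nonzero bounded real function $f$ on $X_0$ with mean zero, and put $Z_g=\sum_hb_g(h)f(x_h)$. Apply (4.2.1) to the cocycles $e^{itZ_g}$ as $t\to0$. It shows that the differences $Z_g-Z_g'$ of independent copies form a tight family.

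The $L^2$- and $L^4$-norms of these differences are both comparable to $\|b_g\|_2$. By the Paley–Zygmund inequality $b$ is bounded, hence a coboundary. So $\beta_1^{(2)}(G)=0$ by [PT, Corollary 2.4]. $\square$

**4.3. Theorem.** *Suppose that $G$ has a finite index subgroup isomorphic to the fundamental group of a compact 3-manifold. If $G$ is nonamenable and $\beta_1^{(2)}(G)=0$, then $G$ is $\mathbb T$-rigid.*

*Proof.* We use the standard facts on 3-manifolds collected in [AFW]. By Lemma 4.1 we may assume that $G=\pi_1M$, with $M$ compact and orientable. Cap off any boundary spheres.

A nonamenable nontrivial free product has positive first $\ell^2$-Betti number. So $M$ is irreducible, and hence aspherical. Then
$$\tfrac12\chi(\partial M)=\chi(M)=\beta_2^{(2)}(G)\ge0,$$
so $\partial M$ is a possibly empty union of tori. These are incompressible, because $M$ is not a solid torus.

By geometrization, a finite family of disjoint incompressible tori cuts $M$ into pieces that are hyperbolic of finite volume or Seifert fibered. Thus $G$ acts on a tree whose edge stabilizers are isomorphic to $\mathbb Z^2$ and whose vertex stabilizers are the groups of the pieces.

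The group of a hyperbolic piece is $\mathbb T$-rigid by Theorem 3.1. The group of a Seifert piece has a subgroup of index at most 2 with infinite center. Popa proved that Bernoulli shifts of nonamenable groups with infinite center are cocycle superrigid [Po2]. Applying this to $w\otimes w^*$ and using Lemmas 2.2 and 4.1, we see that every nonamenable vertex stabilizer is $\mathbb T$-rigid.

An amenable piece with nonempty boundary is $T^2\times[0,1]$ or the twisted interval bundle over the Klein bottle. The corresponding vertices have valence at most 2, and their edge stabilizers are normal in the vertex stabilizer. Since $G$ is nonamenable, some vertex stabilizer is therefore nonamenable.

Given a weak 1-cocycle $w$, untwist it on this stabilizer. If $G_w$ contains the stabilizer of a vertex, it also contains the stabilizer of each neighbor. This follows from 4.1.2° if the latter is nonamenable, and from 4.1.1° otherwise. So $G_w$ contains the infinite normal subgroup generated by all vertex stabilizers. By 4.1.1°, $G_w=G$. $\square$

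Theorem 4.3 and Lemma 4.2 together give the Theorem in the introduction.

**4.4. Corollary.** *Suppose that $G$ has a normal subgroup as in Theorem 4.3, for instance a lattice in $PSL_2(\mathbb C)$. Then every Bernoulli shift $\sigma$ of $G$ has $H^1(\sigma)=\mathrm{Char}(G)$. Moreover, every measurable cocycle of $\sigma$ with values in a locally compact second countable abelian group is cohomologous to a homomorphism.*

*Proof.* A lattice has a torsion-free subgroup of finite index, by Selberg's lemma. The first assertion follows from Theorems 3.1 and 4.3 and Lemma 4.1.

Let $w$ have a locally compact abelian target. By the first assertion, the cocycle $w(x)w(x')^{-1}$ on $X\times X$ becomes a coboundary after composition with any character of the target. By the theorem of Moore and Schmidt [MS], it is itself a coboundary. By [Po1, Theorem 3.1], this implies that $w$ is cohomologous to a homomorphism. $\square$

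The group of a nontrivial knot contains a nonabelian free group, has abelianization $\mathbb Z$, and has $\beta_1^{(2)}=0$ by [LL]. This gives the last assertion of the Corollary in the introduction.

**4.5. Remark.** We do not prove the corresponding characterization for all finitely presented groups, or for all hyperbolic groups. Lemma 3.2 depends on the exact balance between the splitting probability $2^{-r}$ and the volume growth $4^r$ in $\mathbb H^3$. The proof also uses commutativity of the target, and we make no claim about nonabelian targets.
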